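\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath, amsfonts}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmab}{Theorem}
\renewcommand{\thethmab}{\Alph{thmab}}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dur}{dur}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\FI}{\mathscr{FI}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
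\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\lw}{{\textstyle\bigwedge}}
\newcommand{\Lotimes}{\otimes^{\mathrm{L}}}
\newcommand{\fiHom}{\mathscr{H}om}
\newcommand{\fiExt}{\mathscr{E}xt}
\newcommand{\arXiv}[1]{\href{http://arxiv.org/abs/#1}{\nolinkurl{arXiv:#1}}}

\title[Twisted commutative algebras of degree four]{The Noetherian property and local cohomology for twisted commutative algebras of degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in characteristic zero, every twisted commutative algebra which is finitely generated in degrees at most four is Noetherian. In particular, the equations and the $i$-th syzygies of the variety of quartics of border strength at most $r$ are generated in degrees independent of the number of variables. We then show that the finite generation of local cohomology, proven by Li and Ramos for $\FI^m$-modules, holds over all of these algebras.
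\end{abstract}

\maketitle

\section{Introduction}

Many of the categories studied in representation stability are module categories over \emph{twisted commutative algebras}, or tca's. In characteristic zero, a tca is a commutative algebra in the category of polynomial functors of one or several vector spaces \cite{SS1}. The $\FI$-modules of Church, Ellenberg, and Farb \cite{CEF} are the modules over $\Sym(V)$, and $\FI^m$-modules are the modules over $\Sym(V_1 \oplus \cdots \oplus V_m)$. In \cite{LR}, Li and Ramos constructed a local cohomology theory for $\FI^m$-modules, proved that it preserves finite generation, and used it to control syzygies.

Results of this kind rest on the \emph{Noetherian property}: submodules of finitely generated modules are finitely generated. Whether every finitely generated tca in characteristic zero has this property is a basic open problem of the subject. It holds for algebras generated in degree one, and more generally for bounded algebras, by work of Snowden \cite{S1}. Nagpal, Sam, and Snowden proved it for $\Sym(\Sym^2 V)$, $\Sym(\lw^2 V)$, $\Sym(V_1 \otimes V_2)$ and some skew-commutative analogs \cite{NSS1,NSS2}. Sam and Snowden added $\Sym(V \oplus \Sym^2 V)$ and $\Sym(V \oplus \lw^2 V)$ \cite{SS3}. In arbitrary degree, Draisma \cite{D} proved the ascending chain condition for radical ideals, and asked whether it holds for all ideals. Ganapathy has shown that the answer to the analogous question in positive characteristic is no \cite{G1,G2}.

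The purpose of this paper is to settle the problem through degree four.

\begin{thmab}\label{main}
Let $k$ be a commutative Noetherian $\Q$-algebra, and let $A$ be a twisted commutative $k$-algebra, in any number of variables, which is finitely generated in total degrees at most $4$. Then every submodule of a finitely generated $A$-module is finitely generated. The same holds if some of the generators are skew-commutative.
\end{thmab}

It follows that finitely generated modules have resolutions by finitely generated free modules. For example, fix $r$ and $i$, and consider the closure of the set of quartic forms in $n$ variables which are sums of at most $r$ reducible forms. The equations and the $i$-th syzygies of this variety are generated in degrees bounded independently of $n$. The same is true for tensors of order four and bounded border partition rank.

If $A$ is a tca in $m$ variables, let $B \subseteq A$ be the ideal of elements having positive degree in every variable. Following \cite[\S 3.1]{LR}, we set $H^i_B(M) = \varinjlim_n \fiExt^i_A(A/B^n,M)$, where $\fiExt$ is the internal Ext functor. Over $\Q$-algebras, our second result extends the finite generation theorem of \cite[\S 3.3]{LR}.

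\begin{thmab}\label{lc}
Let $A$ be as in Theorem \ref{main}, and let $M$ be a finitely generated $A$-module. Then $H^i_B(M)$ is finitely generated for every $i \geq 0$.
\end{thmab}

\begin{remark}
Degree four differs in kind from the lower degrees. A cubic which satisfies a non-trivial $\mathrm{GL}$-stable equation vanishes on a subspace of bounded codimension \cite{DES}, and so can be studied using Grassmannians. A quartic may instead be a sum of products of quadrics \cite{BDE}, and the quartics of bounded strength do not even form a closed set \cite{BBOV}. We handle this with a birational, but non-proper, parametrization whose fiber over the origin is small. Our methods do not settle degrees five and higher; see Remark \ref{five}.
\end{remark}

Several earlier ideas enter the proof. Deducing the Noetherian property from finiteness of Tor is the strategy of \cite{NSS1}. Differentiating an equation of minimal degree is the method of \cite{D}. The use of super vector spaces to study prime ideals is from \cite{S2}. Our embeddings into standard modules are modeled on Nagpal's complex for $\FI$-modules \cite{N}, as used in \cite{LR}. The one explicit computation we need is due to Raicu and Weyman \cite{RW}.

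The paper is organized as follows. Section 2 treats:
\begin{itemize}
\item polynomial superfunctors, algebras and their points (Section 2.1);
\item shift functors, torsion and generic freeness (Section 2.2);
\item homology, and a strengthening of the Noetherian property which we call tameness (Section 2.3).
\end{itemize}
In Section 3 we build an algebraic substitute for sheaf cohomology on a super Grassmannian, and apply it to algebras constructed from boundedly many quadrics. Section 4 contains the argument for quartics, and the proofs of Theorems \ref{main} and \ref{lc}.

\section{Background}

\subsection{Basic definitions}

Unadorned tensor products are over $\Q$. We write $\Pi$ for the change of parity, and suppress Koszul signs. The standard facts on Schur functors of super vector spaces used below can be found in \cite[Chapter 3]{CW}.

\begin{definition}
An \textbf{object} is a functor $N = \bigoplus_\lambda N_\lambda \otimes \bS_\lambda$ of a super vector space $V$, where $\bS_\lambda$ is a Schur functor and $N_\lambda$ is a super vector space over $\Q$. The summand indexed by $\lambda$ has \textbf{degree} $|\lambda|$.

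An \textbf{algebra} is a quotient $R$ of $S = k \otimes \Sym(P)$, where $k$ is a Noetherian supercommutative $\Q$-algebra in degree $0$, and $P$ is an object of finite length in positive degrees. We call $S$ a \textbf{cover} of $R$. Ideals and modules are taken in the category of objects. A module is \textbf{finitely generated} if it is a quotient of a \textbf{free} module $R \otimes U$ with $U$ of finite length. A non-zero algebra is \textbf{prime} if products of non-zero ideals are non-zero.
\end{definition}

Set $\bV = \Q^{\infty|\infty}$ and $\g = \mathfrak{gl}(\infty|\infty)$. Subobjects of $N$ correspond to graded subspaces of $N(\bV)$ which are stable under $\g$; we call such subspaces \textbf{stable}. A \textbf{multilinear element} of $N$ is an even or odd natural map $V^{\otimes n} \to N$, and these span an $\mathfrak{S}_n$-module $N[n]$. Specializing a multilinear element at distinct basis vectors of $\bV$, of any parities, does not change the subobject that it generates.

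\begin{definition}
A \textbf{point} of $R$ is a homomorphism from $R(\bV)$ to a field $L$. It is \textbf{dense} if it kills no non-zero ideal of $R$. A point turns multilinear elements into multilinear forms on $\bV_L = L \otimes \bV$. It may be restricted to any graded subspace of finite codimension, and since such a subspace is isomorphic to $\bV_L$, the restriction is again a point.

A multilinear form has \textbf{finite partition rank} if it is a finite sum of products of two forms in complementary non-empty sets of arguments. For bilinear forms we simply say \textbf{finite rank}.
\end{definition}

The following is a form of the derivative argument of \cite{D,BDE}.

\begin{lemma}\label{relation}
Let $C \subseteq R$ be algebras, let $P$ be of finite length and pure of degree $d \geq 1$, and let $C \otimes \Sym(P) \to R$ be a map of $C$-algebras which is not injective. Let $\{y_t\}$ be a basis of $P[d]$. Then there are multilinear elements $h_t$ of $R$, in a common set of arguments and not all zero, with the following property. For every specialization of these arguments, the $d$-linear form $\sum_t h_t y_t$ with values in $R(\bV)$ is the sum of a form of finite partition rank and a linear combination of multilinear elements of $C$ with all but $d$ arguments specialized.
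\end{lemma}

\begin{proof}
Take a non-zero multilinear element $f$ of the kernel, whose polynomial degree in $P$ is minimal. This degree is positive, so some term of $f$ has a factor from $P$, say with set of arguments $I$. Write $f = \sum_t h_t y_t + f'$, where the $y_t$ have arguments $I$, and no term of $f'$ has a factor from $P$ with arguments $I$. By minimality, a non-zero $h_t$ remains non-zero in $R$. In each term of $f'$, the arguments in $I$ are either divided among several factors, or all belong to the factor from $C$.
\end{proof}

\begin{definition}
A partition lies in the \textbf{$(a|b)$-hook} if it does not contain the box $(a+1,b+1)$. This happens exactly when $\bS_\lambda(\Q^{a|b}) \neq 0$. We write $\h_{a|b}N$ for the sum of the isotypic components of $N$ which do not lie in this hook. If $N$ is a module, then this is a submodule.

Let $\nu_\rho(\lambda)$ be the number of boxes $(i,j)$ of $\lambda$ with $i,j > \rho$, and let $\nu_\rho(N)$ be the supremum over the $\lambda$ occurring in $N$. We call $N$ \textbf{bounded} if $\nu_\rho(N)$ is finite for some $\rho$, or equivalently if $N$ lies in some hook.
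\end{definition}

Writing $\dur(\lambda)$ for the side of the largest square in $\lambda$, we have
\begin{equation}\label{nu}
\dur(\lambda) \leq \rho + \sqrt{\nu_\rho(\lambda)}, \qquad \nu_{\rho+\sigma}(N \otimes N') \leq \nu_\rho(N) + \nu_\sigma(N').
\end{equation}
For the second inequality, note that $\bS_\lambda$ is a summand of $\bS_\mu \otimes V^{\otimes \nu_\rho(\lambda)}$ with $\mu$ in the $(\rho|\rho)$-hook, and that the sizes of hooks add under tensor products. Note also that $\nu_0$ is the maximal degree.

\subsection{The shift functors and torsion}

\begin{lemma}\label{nil}
If $J$ is a finitely generated ideal of an algebra, and every element of $J(\bV)$ is nilpotent, then $J$ is nilpotent.
\end{lemma}

\begin{proof}
Snowden \cite[\S 3]{S2} proves that a finite length subobject of a tca is nilpotent if all of its elements are nilpotent on all super vector spaces. If $U \subseteq J$ is simple, then $U^2$ has even multiplicity spaces. It therefore generates a tca in the sense of \cite{S2}, and is nilpotent.
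\end{proof}

\emph{For the rest of this subsection, $R$ is a prime algebra.} A module is \textbf{torsion} if each of its finitely generated submodules is killed by a non-zero ideal. The next lemma is essentially in \cite[\S 2]{S2}.

\begin{lemma}\label{nzd}
If $h \in R(\bV)$ is even and not nilpotent, then the elements of $M(\bV)$ killed by a power of $h$ form a torsion submodule of $M$. In particular, $h$ is a non-zero-divisor in $R(\bV)$.
\end{lemma}

\begin{proof}
If $h^n x = 0$ and $X \in \g$, then $h^{n+1}Xx = 0$, so these elements form a submodule. Specialize a multilinear element of this submodule at basis vectors not involved in $h$, obtaining $x$ with $h^n x = 0$. The two sets of basis vectors can be substituted independently. Thus the ideal generated by $h^n$ kills the submodule generated by $x$.
\end{proof}

\begin{definition}
Let $K$ be the localization of $R(\bV)$ at its even non-nilpotent elements. This is a local ring containing $R(\bV)$, whose maximal ideal consists of nilpotents. We write $\kappa$ for its residue field, and call $\xi: R(\bV) \to \kappa$ the \textbf{generic point}. We abbreviate $K \otimes_{R(\bV)} M(\bV)$ to $M_K$, and similarly define $M_\kappa$.

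For a finite-dimensional super vector space $E$, the \textbf{shift functor} is given by $(\Sigma_E N)(V) = N(E \oplus V)$. We write $R_E$ and $M_E$ for the localizations of $\Sigma_E R$ and $\Sigma_E M$ at the even non-nilpotent elements of $R(E)$. The degree $0$ part of $R_E$ is an Artinian local ring.
\end{definition}

By Lemmas \ref{nil} and \ref{nzd}, the point $\xi$ is dense, \emph{the only stable ideals of $K$ are $0$ and $K$}, and $M$ is torsion if and only if $M_K = 0$. The natural map $M \to M_E$ has torsion kernel. Choosing a decomposition $\bV = E \oplus \bV'$, we view $R_E(\bV')$ as a subring of $K$.

The following is a version, for prime superalgebras, of the shift theorems of \cite{BDES,S3}.

\begin{theorem}\label{shift}
Let $M$ be a finitely generated $R$-module. Then $M_E$ is a free $R_E$-module for all sufficiently large $E$, and $M_K$ is a free $K$-module. Consequently, on the category of all $R$-modules, the functor $M \mapsto M_\kappa$ is exact and kills only torsion modules.
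\end{theorem}

\begin{proof}
Let $\overline{R}_E$ be the quotient of $R_E$ by its largest ideal consisting of nilpotents. Its degree $0$ part is a field. An $\overline{R}_E$-module $N$ gives a module over $\overline{R}_{E \oplus E'}$, by shifting and extending scalars. We claim that a finitely generated $N$ becomes free for some $E'$.

Choose a surjection $\overline{R}_E \otimes U \to N$ with $U$ minimal. We induct on the top degree $\delta$ of $U$, and then on the length of $U_\delta$. If the kernel lies in $\overline{R}_E \otimes U_{<\delta}$, then $N$ is the direct sum of a free module and a module generated in lower degrees, and we are done. Otherwise, some multilinear relation has a non-zero component $\sum_t b_t \otimes u_t$, where the $u_t$ form a basis of $U[\delta]$ in a set of arguments $I$, and the $b_t$ involve the other arguments. Say $b_1 \neq 0$. Specialize the other arguments to a basis of a space $E'$, with parities chosen so that $b_1$ is not nilpotent. Now pass to $\overline{R}_{E \oplus E'}$, and reduce modulo its ideal of positive degree elements. The degree $\delta$ part of $\Sigma_{E'}U$ is still $U_\delta$, and our relation has become the non-zero relation $\sum_t b_t u_t = 0$. Thus the length of $U_\delta$ drops, which proves the claim.

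By Nakayama's lemma, for large $E$ we obtain a surjection $R_E \otimes U \to M_E$ which is an isomorphism over $\overline{R}_E$. Let $\{e_i\}$ be a basis of $U(\bV')$. The coefficients of all relations $\sum_i a_i e_i = 0$ in $M_K$ then generate a proper ideal of $K$. Applying $X \in \g$ to a relation, and expressing each $Xe_i$ in terms of the $e_j$, shows that this ideal is stable. It is therefore zero, so $M_K$ and $M_E$ are free. Taking direct limits, $M_K$ is flat for every module $M$, and the last statement follows.
\end{proof}

\begin{lemma}\label{fitting}
Let $N$ be an object of finite length. Let $\mathcal{R} \subseteq \Hom_\Q(N(\bV),K)$ be a stable $K$-submodule whose image $\overline{\mathcal{R}}$ in $\Hom_\Q(N(\bV),\kappa)$ is finite-dimensional. Then there is a quotient $\cQ$ of $R \otimes N$ such that every element of $\mathcal{R}$ factors through $\cQ_K$, and $\cQ_\kappa$ is dual to $\overline{\mathcal{R}}$.
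\end{lemma}

\begin{proof}
Choose $\phi_1,\ldots,\phi_n \in \mathcal{R}$ lifting a basis of $\overline{\mathcal{R}}$, and dual vectors $e_1,\ldots,e_n$ in $K \otimes N(\bV)$. Set $\cK = \bigcap_j \ker \phi_j$, and let $I$ be the proper ideal generated by the values of $\mathcal{R}$ on $\cK$. For $y \in \cK$ and $X \in \g$ we have $\phi_j(Xy) = \pm (X\phi_j)(y) \in I$, so $Xy \in \cK + \sum_j Ie_j$. Hence $X(\phi(y)) = (X\phi)(y) \pm \phi(Xy)$ lies in $I$ for all $\phi \in \mathcal{R}$. Thus $I = 0$ and $\cK$ is stable. Take the quotient of $R \otimes N$ by its intersection with $\cK$.
\end{proof}

\subsection{Homology and tameness}

\begin{definition}
Given a map of objects $U \to S$ and an $S$-module, or complex of $S$-modules, $M$, we write $H_i(U;M)$ for the homology of the Koszul complex $\lw^\bullet U \otimes M$. If $S = k \otimes \Sym(P)$, then the \textbf{homology} of $M$ is
\[
H_i(M) = H_i(P;M) = \Tor_i^S(M,k).
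\]
We call $M$ \textbf{tame} if each $H_i(M)$ is a finitely generated $k$-module object, $H_i(M) = 0$ for $i \ll 0$, and there are constants $\rho$ and $c$ such that
\begin{equation}\label{tame}
\nu_\rho(H_i(M)) \leq c(|i|+1) \quad \text{for all } i.
\end{equation}
An algebra is \textbf{tame} if all of its finitely generated modules are tame. It is \textbf{critical} if it is not tame, but all of its proper quotients are.
\end{definition}

Adding redundant generators $P'$ to a cover tensors the homology of a module with $\lw^\bullet P'$. The tameness of a module therefore does not depend on the cover. If two terms of an exact triangle are tame, then so is the third.

\begin{proposition}\label{basic}
\leavevmode
\begin{enumerate}
\item A finitely generated module which satisfies \eqref{tame} is tame.
\item The kernel of a surjection from a finitely generated module to a tame module is finitely generated. In particular, tame algebras are Noetherian.
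\item Every algebra which is not tame has a critical quotient.
\item A critical algebra is prime. A finitely generated module over it is tame if it admits a map with torsion kernel and tame image.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), the object $H_i(M)$ is bounded, so there is a finite-dimensional $E$ on which none of its Schur functors vanish. By the Hilbert basis theorem for $S(E)$, the module $H_i(M)(E)$ is finitely generated over $k$. Part (2) follows from the long exact sequence and the graded Nakayama lemma.

For (3), take a chain of ideals whose quotients are not tame. If the quotient by their union were tame, then the union would be finitely generated by (2), and so would belong to the chain. Thus Zorn's lemma applies. For (4), suppose $J_1J_2 = 0$ with $J_1,J_2 \neq 0$. Then $J_1$ is finitely generated by (2), so $J_1M$ and $M/J_1M$ are tame for each finitely generated $M$, a contradiction. Finally, the kernel in the last statement is finitely generated by (2), and is therefore a module over a proper quotient.
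\end{proof}

Our main tool for proving tameness says that it is enough to be, generically, a summand of a tame complex.

\begin{proposition}\label{retract}
Let $R$ be a critical algebra with cover $S$, and let $M$ be a finitely generated torsion-free $R$-module. Suppose that there are maps $M \to G \to \widehat{M}$ in the derived category of $S$-modules such that:
\begin{enumerate}
\item $G$ is tame;
\item the $H^a(\widehat{M})$ are $R$-modules, zero for $a < 0$ and torsion for $a > 0$;
\item $M_K \to H^0(\widehat{M})_K$ is an isomorphism.
\end{enumerate}
Then $M$ is tame.
\end{proposition}

\begin{proof}
Call a complex \emph{finite} if it is quasi-isomorphic to a bounded above complex of finitely generated free $S$-modules. By the graded Nakayama lemma, tame complexes are finite. Call an ideal $J \subseteq S$ \emph{large} if it is the preimage of a non-zero ideal of $R$. Then $S/J$ is tame, so $J$ is finite.

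The cone $\cT$ of $M \to \widehat{M}$ has torsion cohomology, in non-negative degrees. The map $G \to \cT$ factors through $\tau_{\leq b}\cT$ for some $b$. The induced map $G \to H^b(\cT)[-b]$ is represented by a chain map with finitely generated image, which is killed by some large ideal $J_b$. Thus $J_b \Lotimes_S G \to \cT$ factors through $\tau_{\leq b-1}\cT$. Its source is again finite. Repeating this, we find large ideals such that $J_0 \Lotimes_S \cdots \Lotimes_S J_b \Lotimes_S G \to \cT$ is zero.

It follows that $G \to \cT$ factors through an iterated extension of complexes $S/J_a \Lotimes_S G_a$, with $G_a$ finite. Applying $\tau_{\geq 0}$, it factors through a bounded complex $\cT_0$ whose cohomology modules are iterated extensions of finitely generated torsion $R$-modules. The image $M'$ of $M$ in $H^0(\cT_0)$ dies in $H^0(\cT)$. So $\cT_0 \to \cT$ factors through the cone $\cT_1$ of $M' \to \cT_0$. The complex $\cT_1$ is tame, and the composite $M \to G \to \cT_1$ is zero.

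Pull back the triangle $M \to \widehat{M} \to \cT$ to a triangle $M \to M_1 \to \cT_1$. The maps from $G$ to $\widehat{M}$ and to $\cT_1$ lift to a map $G \to M_1$. The two resulting maps $M \to M_1$ differ by an endomorphism of $M$ which dies in $\widehat{M}$. They are equal, because $M \to H^0(\widehat{M})$ is injective. The kernel of $H_i(M) \to H_i(G)$ is therefore contained in the image of $H_{i+1}(\cT_1)$, and $M$ is tame.
\end{proof}

\section{Hook cohomology}

\subsection{Definition and first properties}

The construction in this section plays the role that pushing forward from a Grassmannian plays in \cite{SS2}. It has the advantage of staying within the category of polynomial functors.

\begin{definition}
A \textbf{pair functor} $\Phi(T' \subseteq T)$ is a quotient $\Phi_1/\Phi_2$, where $\Phi_2 \subseteq \Phi_1 \subseteq N(T)$ for some object $N$, and $\Phi_1$ and $\Phi_2$ are natural in the pair of super vector spaces $T' \subseteq T$. Explicitly, writing $T = T' \oplus T''$, they are subfunctors in the two variables $T'$ and $T''$ which are preserved by $\Hom(T'',T') \subseteq \mathfrak{gl}(T)$.
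\end{definition}

Filtering by degree in $T'$, we see that each pair functor has a filtration whose quotients are sums of the functors $\bS_\alpha(T') \otimes \bS_\mu(T/T')$.

\begin{definition}
Fix an integer $\sigma \geq 1$. Given a linear map $\tau: V \to Q$, set
\[
T' = V \oplus \Pi Q \ \subseteq \ T = V \oplus \Pi Q \oplus Q,
\]
with $\Pi Q$ in cohomological degree $1$. Define a differential on $T$ by $\partial v = -\Pi \tau v$ and $\partial q = \Pi q$. Its image lies in $T'$, so it acts on every pair functor $\Phi$. It kills the image of the map $\iota: V \to T$ given by $\iota v = v + \tau v$.

View $\Phi(T' \subseteq T)$ as a functor of $V$ and $Q$. Let $\Gamma\Phi(V,Q)$ be its quotient by the sum of the isotypic components, in the variable $Q$, which lie outside of the $(\sigma|\sigma)$-hook. The differential descends to this quotient, since it can only enlarge partitions in the variable $Q$. Setting $Q = V$ and $\tau = \mathrm{id}$, we obtain a complex of objects $\Gamma\Phi$. We call its cohomology the \textbf{hook cohomology} of $\Phi$.
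\end{definition}

The functor $\Gamma$ is exact. If $\Phi$ is a module over the pair functor $S(T)$, then $\Gamma\Phi$ is a complex of $S$-modules by means of $\iota$.

\begin{lemma}\label{amplitude}
If $\bS_\lambda$ occurs in $H^a(\Gamma(\bS_\alpha(T') \otimes \bS_\mu(T/T')))$, then $\mu$ lies in the $(\sigma|\sigma)$-hook, and for all $\rho$,
\[
|\lambda| = |\alpha|+|\mu|, \qquad \nu_{\rho+\sigma}(\lambda) \leq \nu_\rho(\alpha), \qquad a \leq 2\sigma\dur(\lambda).
\]
\end{lemma}

\begin{proof}
The terms of the complex are sums of objects $\bS_\beta \otimes \bS_\gamma$, where $\beta \subseteq \alpha$, and $\gamma \supseteq \mu$ lies in the hook. By \eqref{nu}, this proves everything but the last inequality.

Take even spaces $U_1$ and $U_2$ of large dimension, and set $U = U_1 \oplus U_2$. Our pair functor is a summand of $\Sym(T' \otimes \Pi U_1 \oplus T/T' \otimes U_2)$. Applying $\Gamma$ to the latter gives the Koszul complex of $V \otimes U_1$ on the ring
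\[
X = \Sym(V \otimes U)/\h_{\sigma|\sigma}\Sym(V \otimes U).
\]
Here $a$ is the degree in $U_1$ minus the homological degree $i$. By \cite{DEP}, the ideal defining $X$ is generated by the isotypic component of the square of side $\sigma+1$.

The theorem of Raicu and Weyman \cite[Theorem 3.1]{RW} gives the following description of $X_i = \Tor_i^{\Sym(V \otimes U)}(X,\Q)$ for $i \geq 1$. For each constituent $\bS_{\lambda^0}(V) \otimes \bS_{\lambda^1}(U)$, there are $q,e \geq 0$ such that
\[
\dur(\lambda^0) \geq \sigma+1+q, \qquad |\lambda^0| = (\sigma+1+q)^2 + e, \qquad i \geq (q+1)^2 + e.
\]
Therefore $|\lambda^0| - i \leq 2\sigma\dur(\lambda^0)$, and this also holds for $i = 0$. Our Koszul homology is computed by a complex with terms $X_i \otimes \Sym(V \otimes U_2)$. Hence $\lambda$ contains some $\lambda^0$ for which $a \leq |\lambda^0| - i$.
\end{proof}

\begin{theorem}\label{gamma}
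Let $S = k \otimes \Sym(P)$, let $\Phi$ be a pair functor which is an $S(T)$-module, and set $E = \Q^{\sigma|\sigma}$. If $\Phi(V \subseteq E \oplus V)$ is a tame $\Sigma_E S$-module, then $\Gamma\Phi$ is a tame complex of $S$-modules.
\end{theorem}

\begin{proof}
For any object $N$, the map $N \otimes \Gamma\Phi \to \Gamma(N(T) \otimes \Phi)$ induced by $\iota$ is a quasi-isomorphism. To see this, filter by the $Q$-degree of the first factor. Passing to the associated graded sets $\tau = 0$ in that factor. Then $N(T)$ is the sum of $N(V)$ and a contractible complex. The contraction is natural in $Q$, so it descends to $\Gamma$.

Let $\cH_j$ be the pair functor $H_j(P(T);\Phi)$. Taking $N = \lw^j P$ above, we obtain a spectral sequence, finite in each degree, in which $H^a(\Gamma\cH_j)$ contributes to $H_{j-a}(\Gamma\Phi)$.

Now $\cH_j(V \subseteq E \oplus V)$ is Koszul homology with respect to the positive degree generators of $\Sigma_E S$ together with the degree $0$ generators $P(E)$. By hypothesis it is finitely generated over $k$, and satisfies $\nu_\rho \leq c(j+1)$. Consider the pairs $(\alpha,\mu)$ occurring in the filtration of $\cH_j$ for which $\mu$ lies in the hook. Since $\bS_\mu(E) \neq 0$, there are finitely many of these, their multiplicities are finitely generated, and $\nu_\rho(\alpha) \leq c(j+1)$. By Lemma \ref{amplitude} and \eqref{nu}, every $\lambda$ in $H^a(\Gamma\cH_j)$ satisfies
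\[
\nu_{\rho+\sigma}(\lambda) \leq c(j+1), \qquad a \leq 2\sigma\left(\rho+\sigma+\sqrt{c(j+1)}\right).
\]
It follows that $i = j-a$ is bounded below, and that $j \leq c'(|i|+1)$ for a constant $c'$. This proves the theorem.
\end{proof}

\begin{corollary}\label{bounded}
If $N$ is a finitely generated bounded $S$-module, then there is a constant $c$ such that $H_i(N)$ lies in degrees at most $c(i+1)$. In particular, $N$ is tame.
\end{corollary}

\begin{proof}
For large $\sigma$ and $\Phi = N(T/T')$ we have $\Gamma\Phi = N$. The module $\Phi(V \subseteq E \oplus V) = N(E)$ is killed by the positive degree generators of $\Sigma_E S$, so it is tame. Its total Koszul homology with respect to the even part of $P(E)$ is finitely generated over $k$. Each further Koszul variable adds a bounded amount to the total degree in $E$ and $V$. Hence $|\alpha|+|\mu| \leq c(j+1)$ in the previous proof, and the bound follows from Lemma \ref{amplitude}.
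\end{proof}

\begin{corollary}\label{partial}
Let $D$ be a tame algebra, and let $U \to D$ be a map from a finite length object in positive degrees such that $D/UD$ is bounded. For each finitely generated $D$-module $N$, there are $\rho$ and $c$ such that $\nu_\rho(H_i(U;N)) \leq c(i+1)$ for all $i \geq 0$.
\end{corollary}

\begin{proof}
Choose a cover with $U \subseteq P$, and work over $S = \Sym(P)$. For large $\sigma$, the objects $N_j = H_j(U;N)$ are modules over $\overline{S} = S/\h_{\sigma|\sigma}S$. Consider the spectral sequence
\[
E^2_{s,j} = \Tor^S_s(\overline{S},N_j) \Longrightarrow \Tor^S_{s+j}(\overline{S},\lw^\bullet U \otimes N).
\]
Resolving $N$ minimally, the abutment in degree $i$ is a subquotient of the object $\bigoplus_j \overline{S} \otimes H_j(N) \otimes \lw^{i-j}U$. By \eqref{nu} it satisfies $\nu_\rho \leq c(i+1)$ for suitable $\rho$ and $c$. Moreover, $E^2_{0,i} = N_i$, and $E^2_{s,j}$ is a subquotient of $H_s(\overline{S}) \otimes N_j$. Enlarging $c$ and applying Corollary \ref{bounded} to $\overline{S}$, we find
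\[
\nu_\rho(N_i) \leq \max\Big\{c(i+1),\ \max_{2 \leq s \leq i+1}\big(\nu_\rho(N_{i-s+1}) + cs\big)\Big\}.
\]
By induction, $\nu_\rho(N_i) \leq 2c(i+1)$.
\end{proof}

\subsection{Descent}

The next theorem allows us to impose on an algebra any equations which its generic point satisfies on a canonical subspace of finite codimension.

\begin{theorem}\label{descent}
Let $R$ be a prime algebra whose proper quotients are tame. Let $\cQ$ be a quotient of $R \otimes V$ such that $\cQ_K$ has finite rank, and set $\bV_0 = \ker(\bV_\kappa \to \cQ_\kappa)$. Suppose that the pair functor $R(T)$ has an ideal $\fb$ such that:
\begin{enumerate}
\item $\xi$ kills $\fb(\bV_0 \subseteq \bV_\kappa)$;
\item the algebra $\Sigma_E R/\fb(V \subseteq E \oplus V)$ is tame for every $E$.
\end{enumerate}
Then $R$ is tame.
\end{theorem}

\begin{proof}
Otherwise $R$ is critical. By Proposition \ref{basic}, it suffices to show that each finitely generated torsion-free module $M$ is tame. Let $S$ be a cover, let $\sigma$ exceed the total rank of the free module $\cQ_K$, and set
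\[
\Phi = M(T)/\fb M(T), \qquad G = \Gamma\Phi.
\]
The complex $G$ is tame by Theorem \ref{gamma}, and $\iota$ induces a map $M \to G$.

The definition of $\Gamma\Phi(V,Q)$ makes sense in any $\Q$-linear abelian tensor category. Applying it to the map of $R$-modules $\tau: R \otimes V \to \cQ$ gives a complex $G'$ of $S \otimes R$-modules, along with a map $G \to G'$. Set
\[
\widehat{M} = \tau_{\geq 0}(G' \Lotimes_{S \otimes R} R).
\]
We will check that $M \to G \to \widehat{M}$ satisfies the hypotheses of Proposition \ref{retract}.

Write $\bV_K = \cK \oplus \cK'$, where $\cK$ is the kernel of $\bV_K \to \cQ_K$. The Schur functors outside of the hook vanish on $\cQ_K$. Therefore $G'_K = \Phi(T' \subseteq T)$, where the pair is formed over $K$ from the map $\bV_K \to \cQ_K$. This pair is the direct sum of the pair $\cK \subseteq \iota\bV_K$ and the pair $X \subseteq X$, where $X$ is the contractible complex $\cK' \to \Pi\cQ_K$. The contraction of $X$ acts on $\Phi$, and shows that the part of positive degree in $X$ is acyclic. Thus $G'_K$ is quasi-isomorphic to $\Phi(\cK \subseteq \bV_K)$.

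It follows that $\widehat{M}_K = M_K/IM_K$, where $I$ is the image of $\fb(\cK \subseteq \bV_K)$ under the multiplication map $R(\bV) \otimes K \to K$. The ideal $I$ is stable because $\cK$ is stable, and it is proper by (1). So $I = 0$, as required.
\end{proof}

\subsection{Consequences for algebras of quadrics}

Products of quadrics are parametrized by determinantal rings in $V^{\otimes 2} \otimes V^{\otimes 2}$. These are generated in degree four, and they are rings of invariants for supergroups which are not reductive. We therefore need to treat a class much larger than the algebras generated in degree two.

\begin{definition}
Set $F_+ = \Sym^2 V$ and $F_- = \lw^2 V$. For an object $N(V,Y_+,Y_-)$ in three variables, we write $N^\flat = N(V,F_+,F_-)$. Let $\C_2$ be the class of quotients of algebras $D^\flat$, where $D$ is an algebra in three variables which is bounded in each variable.
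\end{definition}

The class $\C_2$ contains every algebra generated in degrees at most $2$. It is closed under shifts, because $F_\pm(E \oplus V) = F_\pm(V) \oplus (E \otimes V) \oplus F_\pm(E)$.

Suppose that $D$ lies in the $(a|b)$-hook in one of its variables $Y$. Singling out one argument of a generator, in all possible ways, gives a pairing $Y \otimes N \to D$ for some object $N$. The induced map $\bS_\mu(Y) \otimes \bS_\mu(N) \to D$ vanishes when $\mu$ is the $(a+1) \times (b+1)$ rectangle. At any point, the pairing therefore has even rank at most $a$ and odd rank at most $b$. In other words,
\begin{equation}\label{rank}
\parbox{0.85\textwidth}{every point of $D$ factors, in the variable $Y$, through a quotient of dimension at most $(a|b)$.}
\end{equation}

\begin{theorem}\label{quadric}
Every algebra in $\C_2$ is tame.
\end{theorem}

\begin{proof}
Say that $D$ lies in the $(a_\pm|b_\pm)$-hook in $Y_\pm$. We induct on $a_+ + b_+ + a_- + b_-$. Suppose that $D^\flat$ has a critical quotient $R$.

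For each of the three variables, apply Lemma \ref{fitting} to the $K$-span of the linear forms given by the above pairing. This is possible by \eqref{rank}. We obtain quotients $\cQ_0$ of $R \otimes V$ and $\cQ_\pm$ of $R \otimes F_\pm$, of finite generic rank, through which the map $D^\flat(\bV) \to K$ factors. By Theorem \ref{shift}, for large $E$ we have $(\cQ_i)_E = R_E \otimes E_i$, with $E_i$ a finite-dimensional super vector space. Evaluating on these bases gives a homomorphism from $D(E_0,E_+,E_-)$ to the degree $0$ part of $R_E$. Thus $R_E$ is generated over its degree $0$ part by the coordinates of the three quotient maps. Let $C \subseteq R_E$ be the subalgebra generated in degrees at most $1$, and set
\[
\mathcal{D} = C \otimes \Sym(Y_+ \otimes E_+^* \oplus Y_- \otimes E_-^*).
\]
We have produced a surjection $\mathcal{D}^\flat \to R_E$, as well as a map $D \to \mathcal{D}$ which lifts $R \to R_E$.

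\emph{Case 1: for some large $E$, the map $\mathcal{D}^\flat \to R_E$ is not injective.} Set $\cQ = \cQ_+ \oplus \cQ_-$. Each $\ell \in \Hom_K(\cQ_K,K)$ defines a bilinear form $q_\ell$ on $\bV$ with values in $K$. The $\ell$ for which $q_\ell$ has finite rank form a stable submodule $\mathcal{L}$, which is non-zero by Lemma \ref{relation}. The coordinates of its elements generate a stable ideal, so some element of $\mathcal{L}$ is non-zero on $\cQ_\kappa$.

Apply Lemma \ref{fitting} to the span of the forms $q_\ell(v,-)$ with $\ell \in \mathcal{L}$. This gives a quotient of $R \otimes V$ of finite generic rank, and every $\xi(q_\ell)$ with $\ell \in \mathcal{L}$ vanishes on the corresponding subspace $\bV_0$. For one sign, say $+$, the image of $F_+(\bV_0)$ in $(\cQ_+)_\kappa$ is therefore a proper subspace. Its dimension $(a|b)$ satisfies $a+b < a_+ + b_+$.

Write $F_+(T) = Y' \oplus Y''$ with $Y' = F_+(T')$. Let $\fb \subseteq R(T)$ be the image of $\h_{a|b}D(T,Y' \oplus Y'',F_-(T))$, where the hook is taken in the variable $Y'$. This is natural in the pair, and $\xi$ kills $\fb(\bV_0 \subseteq \bV_\kappa)$. The algebra $\Sigma_{E'} R/\fb$ is a quotient of $(D'/\h_{a|b}D')^\flat$, where
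\[
D' = D\big(E' \oplus V,\ Y_+ \oplus (E' \otimes V) \oplus F_+(E'),\ Y_- \oplus (E' \otimes V) \oplus F_-(E')\big)
\]
and the hook is taken in $Y_+$. It is tame by induction. So $R$ is tame by Theorem \ref{descent}, a contradiction.

\emph{Case 2: $\mathcal{D}^\flat = R_E$ for all large $E$.} If $N$ is a finitely generated $D$-module, then $N^\flat$ is tame. Indeed, Koszul homology commutes with substitution, and Corollary \ref{bounded}, applied to $N(V,V,V)$, bounds its degrees linearly.

Say that an $R$-module has \emph{level} $\leq \delta$ if it is a quotient of a finite sum of modules $\cQ^{\otimes_R n} \otimes U$, with $U$ of finite length in degrees $\leq \delta$. Every finitely generated module has some level, and modules of negative level are zero. We prove that a module $M$ of level $\leq \delta$ is tame, by induction on $\delta$.

Choose $E$ such that $M_E = R_E \otimes U'$. Then $M_E = \mathcal{N}^\flat$ for the $D$-module $\mathcal{N} = \mathcal{D} \otimes U'$. Write $F = F_+ \oplus F_-$, $Y = Y_+ \oplus Y_-$ and $E_2 = E_+ \oplus E_-$. On the generators $F^{\otimes n} \otimes U$, the map $\phi: M \to M_E$ is the product of two maps. The first is obtained by applying $\flat$ to the tautological map $Y^{\otimes n} \to \mathcal{D} \otimes E_2^{\otimes n}$. The second is a map of objects
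\[
\psi: E_2^{\otimes n} \otimes U \longrightarrow \mathcal{N}^\flat.
\]
Write $\psi = \psi_0 + \psi_1$, where $\psi_0$ is the component of degree $0$ in $Y$. The contribution of $\psi_0$ to $\phi$ is $\chi^\flat$, for a map $\chi: Y^{\otimes n} \otimes U \to \mathcal{N}$. The source of $\psi_1$ has degree at most $\delta$. Its contribution therefore lands in $X^\flat$, for a finite length subobject $X \subseteq \mathcal{N}$ of degree less than $\delta$ in the variable $V$. We may take $X$ to be a finite sum of objects $\Sym^j(Y_+ \otimes E_+^* \oplus Y_- \otimes E_-^*) \otimes U_j$, with $U_j \subseteq C \otimes U'$.

Let $N_1 \subseteq \mathcal{N}$ be the $D$-module generated by these objects $X$, and let $N_2$ be generated by $N_1$ and the images of the maps $\chi$. Then $N_2^\flat = \phi(M) + N_1^\flat$. The coordinate maps $R \otimes F_\pm \otimes E_\pm^* \to R_E$ factor through $\cQ_\pm \otimes E_\pm^*$, so $N_1^\flat$ has level $\leq \delta-1$. The same is then true of $N_2^\flat/\phi(M)$, which is tame by induction. Since $N_2^\flat$ is tame, so is $\phi(M)$. By Proposition \ref{basic}, $M$ is tame. This again contradicts the choice of $R$.
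\end{proof}

\section{The Noetherian property and local cohomology}

\subsection{Definitions}

\begin{definition}
For $d \in \{3,4\}$ and $s \geq 0$, let $\C_{d,s}$ be the class of quotients of algebras $C \otimes \Sym(P)$, where $C \in \C_{d-1}$, and $P$ is pure of degree $d$ and of length at most $s$. Set $\C_d = \bigcup_s \C_{d,s}$.
\end{definition}

Every algebra generated in degrees at most $d$ lies in $\C_d$. The class $\C_{d,s}$ is closed under quotients, under shifts, and under tensor products with members of $\C_{d-1}$ which are finitely generated over $\Q$.

There are three ways $\pi$ to divide four arguments into two pairs. The \textbf{$\pi$-rank} of a $4$-linear form is its rank as a pairing between the two tensor squares. Any two of these divisions cross, and this has the following consequence.

\begin{lemma}\label{cross}
For each $r$ there is an integer $t(r)$ with the following property. Let $\omega_\pi$ be three $4$-linear forms on a finite-dimensional super vector space $E$ over a field. If each $\omega_\pi$ has $\pi$-rank at most $r$, and $\sum_\pi \omega_\pi = 0$, then all three forms factor through a common graded quotient of $E$ of dimension at most $t(r)$.
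\end{lemma}

\begin{proof}
Koszul signs depend only on the parities of the arguments. They change ranks by a bounded factor, so we may ignore them. Write
\[
\omega_{12|34} = \sum_{i=1}^{n} a_i(v_1,v_2)\,b_i(v_3,v_4)
\]
with $n \leq r$ minimal. Choose $n$ values of $(v_3,v_4)$ on which the $b_i$ are independent. At each of these values, the other two forms become bilinear forms in $(v_1,v_2)$ of rank at most $r$. Thus each $a_i$ has rank at most $2r^2$. By symmetry, this holds for all of the at most $6r$ bilinear forms involved. Take the quotient by the largest graded subspace contained in all of their left and right kernels.
\end{proof}

\subsection{Theorem \ref{main} for one generator satisfying an equation}

\begin{theorem}\label{onegen}
Let $d \in \{3,4\}$, and assume that every algebra in $\C = \C_{d,s}$ is tame. Let $W$ be a simple object of degree $d$, and let $\fa \subseteq \Sym(W)$ be a non-zero ideal. Then $C \otimes \Sym(W)/\fa$ is tame for every $C \in \C$.
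\end{theorem}

\begin{proof}
Call a quotient $R$ of $\Sym(W)$ \emph{good} if $C \otimes R$ is tame for every $C \in \C$. Suppose that the theorem fails. The argument of Proposition \ref{basic} then gives a prime quotient $R$ of $\Sym(W)/\fa$ which is not good, but whose proper quotients are all good. We use $K$, $\kappa$ and $\xi$ for this algebra. We also view $R$ as a quotient of $A = \Sym(\Pi^p V^{\otimes d})$, where $p$ is the parity of $W$.

\emph{Step 1: $R \otimes V$ has no non-zero proper torsion-free quotient.} Suppose that $\cQ$ is one. Take a multilinear relation $\sum_{i=1}^n a_i \otimes v_i$, where $a_i$ involves the arguments other than $v_i$, and $a_1 \neq 0$. If $\xi(a_1)(u_2,\ldots,u_n) \neq 0$, then this relation shows that $u_2,\ldots,u_n$ span $\cQ_\kappa$. Such vectors exist because $\xi$ is dense, so $\cQ_K$ has finite rank. Since $\cQ_\kappa \neq 0$, we also see that $\xi(a_1)$ vanishes on $\bV_0 = \ker(\bV_\kappa \to \cQ_\kappa)$.

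For some $C \in \C$, the algebra $C \otimes R$ has a critical quotient $R'$. The map $R \to R'$ is injective, as the proper quotients of $R$ are good. Apply Theorem \ref{descent} to $R'$, the module $R' \otimes_R \cQ$, and the ideal $\fb$ generated by the values of $a_1$ on $T'$. The algebra $\Sigma_E R'/\fb$ is a quotient of
\[
\Sigma_E C \otimes \Sym(\Sigma_E W/W) \otimes R/(a_1),
\]
which is tame because $R/(a_1)$ is good. So $R'$ is tame, a contradiction.

\emph{Step 2: a dense point $y$ of $R$ remains dense on every graded subspace of finite codimension.} It suffices to treat the kernel of a non-zero linear form $l$, say of parity $\epsilon$. Suppose that a non-zero multilinear element $f$ of $R$ vanishes on $\ker l$ at $y$. After scaling $l$ by an indeterminate, the largest ideal of $R \otimes \Sym(\Pi^\epsilon V)$ killed by the point $(y,l)$ is homogeneous in $l$. The quotient $R'$ by this ideal is prime, and it contains $R$. The ideal is non-zero, since it contains
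\[
f\big(l(e_1)v_1 \mp l(v_1)e_1,\ \ldots,\ l(e_n)v_n \mp l(v_n)e_n\big),
\]
where the sign is chosen to put the arguments in $\ker l$.

Take a non-zero multilinear element of this ideal, of minimal degree in $l$. Choose an argument $v$ which is an argument of $l$ in some term. We obtain an identity in $R'$ of the form
\[
h\, l(v) + \sum_j c_j\, r_j(v) = 0,
\]
where the $r_j$ come from $R$, and $h$ and the $c_j$ do not involve $v$. By minimality $h \neq 0$ in $R'$. Specialize the other arguments so that $h$ is not nilpotent. The finitely many linear forms $r_j$ have a common non-zero null vector $u \in R(\bV) \otimes \bV$. This follows by restricting them to a large finite-dimensional subspace, and comparing lengths over the degree $0$ part of a suitable $R_E$. Then $l(u) = 0$ in $R'$ by Lemma \ref{nzd}. The part of $R'$ of degree one in $l$ is now a non-zero proper torsion-free quotient of $R \otimes V$, contrary to Step 1.

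\emph{Step 3: the generic point.} Let $x$ be the $d$-linear form given by $\xi$ on the generators of $A$. Since $W[d]$ is absolutely irreducible, Lemma \ref{relation} shows that $x$ has finite partition rank. The terms having a linear factor vanish on a subspace of finite codimension. If $d = 3$, then Step 2 says that the origin is dense. Thus $R = \Q$, which is good, and we are done. From now on $d = 4$.

Over some extension of $\kappa$, and on some graded subspace of finite codimension, we can write
\begin{equation}\label{sum}
x = \sum_\pi \omega_\pi, \qquad \omega_\pi = \sum_{i=1}^{r_\pi} q_{\pi,i} \otimes q'_{\pi,i},
\end{equation}
where the $q_{\pi,i}$ and $q'_{\pi,i}$ are homogeneous bilinear forms in the two pairs of $\pi$. Make all of these choices so that $r = \sum_\pi r_\pi$ is minimal. Let $a_\pi$ and $b_\pi$ count the even and odd forms among the $q_{\pi,i}$. Let $Z_\pi$ be the quotient of $\Sym(\Pi^p Y \otimes Y')$ by the ideal $\h_{a_\pi|b_\pi}$, taken in $Y$, with $V^{\otimes 2}$ then substituted for $Y$ and $Y'$. Its points are the forms of $\pi$-rank at most $(a_\pi|b_\pi)$. The algebra $Z = \bigotimes_\pi Z_\pi$ lies in $\C_2$, and addition of forms defines a map $A \to Z$.

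By Step 2, some dense point of $R$ lifts to $Z$, so $R \to R \otimes_A Z$ is injective. Hence $(R \otimes_A Z)_K \neq 0$, and $\xi$ itself lifts to a point of $Z$ over some algebraically closed field $L$. We may therefore assume that \eqref{sum} holds on all of $\bV_L$. For fixed $\pi$, no non-trivial linear combination of the $q_{\pi,i}$ has finite rank. Otherwise we could restrict to its kernel and lower $r$. The same is true of the $q'_{\pi,i}$.

\emph{Step 4: the module $(R \otimes_A Z)/R$ is torsion.} Set $t = t(2r)$. The combinations of the $q_{\pi,i}$ which have rank at most $t$ on $E \subseteq \bV$ form a closed subset of a projective space. As $E$ grows, these sets decrease and have empty intersection. So for large $E$ they are empty, and likewise for the $q'_{\pi,i}$. Fix such an $E$. We claim that the fiber $L \otimes_{A(E)} Z(E)$ over $x$ is equal to $L$.

If $(\omega_\pi + \beta_\pi)_\pi$ is an $L$-point of the fiber, then $\beta_\pi$ has $\pi$-rank at most $2r$, and $\sum_\pi \beta_\pi = 0$. By Lemma \ref{cross}, $\beta_\pi \in \Omega \otimes \Omega$ for a space $\Omega$ of bilinear forms of rank at most $t$. The span of the $q_{\pi,i}$ and the span of the $q'_{\pi,i}$ both meet $\Omega$ trivially. The $\pi$-rank of $\omega_\pi + \beta_\pi$ is therefore $r_\pi$ plus that of $\beta_\pi$, and so $\beta_\pi = 0$.

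Next let $(\beta_\pi)_\pi$ be an even or odd tangent vector to the fiber. Let $\mu$ be the $(a_\pi+1) \times (b_\pi+1)$ rectangle, and let $\mu^-$ be $\mu$ without its corner. The equations of $Z_\pi$ say that $\bS_\mu$ of the pairing vanishes. Their derivative at $\omega_\pi$ includes the tensor product of $\bS_{\mu^-}(\omega_\pi)$, which is non-zero, with the restriction of $\beta_\pi$ to the left and right kernels of $\omega_\pi$. That restriction is thus zero, which means that
\[
\beta_\pi = \sum_i \big(q_{\pi,i} \otimes s_i' + s_i \otimes q'_{\pi,i}\big)
\]
for some forms $s_i$ and $s_i'$. Lemma \ref{cross} again gives $\beta_\pi \in \Omega \otimes \Omega$. Reducing the two factors modulo the two spans kills $\beta_\pi$, and is injective on $\Omega \otimes \Omega$. So $\beta_\pi = 0$, and the claim is proven.

By Nakayama's lemma over the degree $0$ part of $R_E$, the map $R(E) \to (R \otimes_A Z)(E)$ becomes surjective after localization. Letting $E$ grow completes this step.

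\emph{Step 5: the algebra $\overline{Z} = Z/A_+Z$ is bounded.} Let $Z_1$ be the generating object of $Z$. By Lemma \ref{cross}, each point of $\overline{Z}(E)$ factors through a quotient of dimension at most $t$. It therefore kills the ideal $\h = \h_{t|t}\Sym(Z_1)$. This ideal is finitely generated by Corollary \ref{bounded}, so its image in $\overline{Z}$ is nilpotent by Lemma \ref{nil}. Thus $\overline{Z}$ has a finite filtration by finitely generated modules over the bounded algebra $\Sym(Z_1)/\h$.

\emph{Step 6: conclusion.} Let $C \in \C$ have cover $k \otimes \Sym(P)$, set $U = P \oplus \Pi^pV^{\otimes 4}$, and let $M$ be a finitely generated $C \otimes R$-module. Set $N = M \otimes_A Z$, and let $M' \subseteq N$ be the image of $M$. Filter $N$ by the $C \otimes R$-modules
\[
N^j = M' + Z_1M' + \cdots + Z_1^jM', \qquad \text{and set} \qquad N' = \bigoplus_{j \geq 1} N^j/N^{j-1}.
\]
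By Step 4, there is a non-zero ideal $J \subseteq R$ such that $JZ_1 \subseteq R$ in $R \otimes_A Z$. This ideal kills $N'$. Multiplication by $Z_1$ raises $j$ by one, and defines an action of $\overline{Z}$ on $N'$. In this way:
\begin{enumerate}
\item $N$ is a finitely generated module over $C \otimes Z$, which is tame because it lies in $\C$;
\item $N'$ is a finitely generated module over $C \otimes \overline{Z} \otimes R/J$, which is tame because $R/J$ is good.
\end{enumerate}
In both cases the quotient of the algebra by $U$ is $C_0 \otimes \overline{Z}$, which is bounded by Step 5. By Corollary \ref{partial}, both $H_i(U;N)$ and $H_i(U;N')$ satisfy a bound of the form \eqref{tame}. Every partition occurring in $H_i(M') = H_i(U;M')$ occurs in $H_i(U;N)$ or in $H_{i+1}(U;N')$. So $M'$ is tame by Proposition \ref{basic}.

The kernel of $M \to M'$ is now finitely generated. By Step 4 it is torsion over $R$, so it is killed by a non-zero ideal of $R$, and is tame. Hence $M$ is tame and $R$ is good. This contradiction concludes the proof.
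\end{proof}

\subsection{The proof of Theorem \ref{main}}

We prove the following stronger statement.

\begin{theorem}\label{full}
Every algebra in $\C_4$ is tame.
\end{theorem}

By Proposition \ref{basic}, this gives Theorem \ref{main} in one variable. In several variables, restriction to the diagonal $V_1 = \cdots = V_m$ is an exact faithful tensor functor which preserves total degree and finite generation. An ascending chain of submodules therefore stabilizes, because its restriction does.

\begin{proof}[Proof of Theorem \ref{full}]
We show that the algebras in $\C_{d,s}$ are tame, by induction on $d$ and then on $s$. Since $\C_{d,0} = \C_{d-1}$, the induction begins with Theorem \ref{quadric}. Suppose that $R$ is a critical quotient of $C \otimes \Sym(P)$, with $C \in \C_{d-1}$ and $P$ of length $s \geq 1$. We may assume that $C \subseteq R$.

\emph{Case 1: $R = C \otimes \Sym(P)$.} If $N$ is a finitely generated $C$-module, then $N \otimes \Sym(P)$ has the same homology as $N$, and is tame. We show that a finitely generated $R$-module $M$, generated in degrees $\leq \delta$, is tame by induction on $\delta$.

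The algebra $R_E$ is the tensor product of a $C$-algebra with $\Sym(P)$. Theorem \ref{shift} therefore gives a map $\phi: M \to N \otimes \Sym(P)$ with torsion kernel, for some $C$-module $N$. We may shrink $N$ so that it is finitely generated in degrees $\leq \delta$. Let $N_1 \subseteq N$ be generated by the elements of degree less than $\delta$. For reasons of degree, the generators of $M$ map into $(N/N_1) \otimes 1$ in $(N/N_1) \otimes \Sym(P)$. Hence
\[
\phi(M) + N_1 \otimes \Sym(P) = N_2 \otimes \Sym(P)
\]
for a submodule $N_2 \subseteq N$. The quotient of this tame module by $\phi(M)$ is generated in degrees less than $\delta$. Thus $\phi(M)$ is tame, and so is $M$.

\emph{Case 2: $C \otimes \Sym(P) \to R$ is not injective.} By \eqref{rank}, the forms which $\xi$ assigns to elements of $C$ are sums of products of forms in fewer than $d$ arguments. By Lemma \ref{relation}, the $y \in \kappa \otimes P[d]$ for which $\xi(y)$ has finite partition rank form a non-zero graded $\mathfrak{S}_d$-submodule. So $P$ has an isotypic component $W_1 \oplus \cdots \oplus W_n$, with each $W_j$ a copy of a simple object $W$, and there is $\ell \in \kappa^n$, say with $\ell_1 = 1$, such that the point $\sum_j \ell_j\, \xi|_{W_j}$ of $\Sym(W)$ has finite partition rank.

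This point factors through a map $\Sym(W) \to \Sym(P')$, where $P'$ has finite length and degrees less than $d$. The kernel $\fa$ of this map is non-zero. Indeed, on $\Q^{e|e}$ the source contains a polynomial ring whose number of variables grows like $e^d$, while the target has $O(e^{d-1})$ generators.

Let $t_1,\ldots,t_n$ be coordinates on $\mathbb{P}^{n-1}$. Let $R_i$ be the quotient of $R[t_1/t_i,\ldots,t_n/t_i]$ by the ideal obtained by evaluating $\fa$ on $\sum_j (t_j/t_i)W_j$. After a linear change of generators, $R_i$ is a quotient of
\[
\Q[t_1/t_i,\ldots,t_n/t_i] \otimes C \otimes \Sym(P/W_i) \otimes \Sym(W)/\fa.
\]
It is tame by induction and Theorem \ref{onegen}. Let $M$ be a finitely generated torsion-free $R$-module. The modules $M \otimes_R R_i$ glue to a sheaf on $\mathbb{P}^{n-1}$. Let $G$ be its \v{C}ech complex for the standard cover. The homology of this sheaf, with respect to a cover of $R$, consists of coherent sheaves on $\mathbb{P}^{n-1}_k$ which satisfy \eqref{tame}. By the finiteness of coherent cohomology, $G$ is tame.

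The ring $(R_1)_K$ is non-zero, as it has the point $(\xi,\ell)$. It is spanned over $K$ by monomials in the $t_j/t_1$, which are killed by $\g$. Among $K$-modules with a compatible action of $\g$, it is therefore a sum of copies of the simple module $K$. So the unit $K \to (R_1)_K$ has an equivariant $K$-linear retraction. Let $\widehat{M}$ be the image of the resulting map $M \otimes_R R_1 \to M_K$. The maps $M \to G \to \widehat{M}$ satisfy the hypotheses of Proposition \ref{retract}, so $M$ is tame.

In both cases $R$ is tame by Proposition \ref{basic}, which is a contradiction.
\end{proof}

\begin{remark}\label{five}
The restriction on the degree is used in Steps 3 through 5 of Theorem \ref{onegen}. In degree five, a product $q \cdot q' \cdot l$ of two quadrics and a linear form can be written as a quadric times a cubic in two ways. The analog of Lemma \ref{cross} therefore fails. The corresponding parametrization has infinite-dimensional generic fibers, and its fiber over the origin is not bounded.
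\end{remark}

\subsection{The proof of Theorem \ref{lc}}

\begin{proof}[Proof of Theorem \ref{lc}]
The functor $\fiHom(V_j,-)$ is the Schur derivative in the $j$-th variable. It is exact, satisfies the Leibniz rule, and sends $\Sym(P)$ to $\Sym(P) \otimes \fiHom(V_j,P)$. It therefore preserves finite generation of $A$-modules. Hence $\fiHom(U,M)$ is finitely generated for each $U$ of finite length. By Theorem \ref{main}, $\fiExt^i_A(N,M)$ is finitely generated whenever $N$ is.

For a non-empty subset $I \subseteq \{1,\ldots,m\}$, let $A_{I,n}$ be the quotient of $A$ consisting of the multi-degrees whose $j$-th entry is less than $n$ for all $j \in I$. Let $B_n \subseteq A$ consist of the multi-degrees whose entries are all at least $n$. The ideals $B_n$ are cofinal with the powers of $B$. There are compatible exact sequences
\[
0 \to A/B_n \to \bigoplus_{|I|=1} A_{I,n} \to \bigoplus_{|I|=2} A_{I,n} \to \cdots \to A_{\{1,\ldots,m\},n} \to 0.
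\]
It thus suffices to show, for fixed $I$ and $i$, that the system $\fiExt^i_A(A_{I,n},M)$ stabilizes.

The module $\fiExt^p_A(A_{I,1},M)$ is finitely generated over $A_{I,1}$, so its degree in the variables of $I$ is bounded. It follows that
\[
\fiExt^p_A(A_{I,1} \otimes U,M) = \fiHom(U,\fiExt^p_A(A_{I,1},M)) = 0
\]
for all $p \leq i+1$, once the degree of $U$ in those variables is large. The kernel of $A_{I,n+1} \to A_{I,n}$ has a finite filtration by $A_{I,1}$-modules of degree at least $n$ in those variables. Resolving these by modules $A_{I,1} \otimes U$, we see that $\fiExt^p_A(-,M)$ vanishes on the kernel for $p \leq i+1$ and $n \gg 0$. This concludes the proof.
\end{proof}

\begin{thebibliography}{BBOV}

\bibitem[BBOV]{BBOV} E. Ballico, A. Bik, A. Oneto, and E. Ventura, \emph{The set of forms with bounded strength is not closed}, \arXiv{2012.01237}.

\bibitem[BDE]{BDE} A. Bik, J. Draisma, and R. H. Eggermont, \emph{Polynomials and tensors of bounded strength}, \arXiv{1805.01816}.

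\bibitem[BDES]{BDES} A. Bik, J. Draisma, R. H. Eggermont, and A. Snowden, \emph{The geometry of polynomial representations}, \arXiv{2105.12621}.

\bibitem[CEF]{CEF} T. Church, J. S. Ellenberg, and B. Farb, \emph{FI-modules and stability for representations of symmetric groups}, Duke Math. J. 164 (2015), 1833--1910.

\bibitem[CW]{CW} S.-J. Cheng and W. Wang, \emph{Dualities and Representations of Lie Superalgebras}, Graduate Studies in Mathematics 144, AMS, 2012.

\bibitem[DEP]{DEP} C. De Concini, D. Eisenbud, and C. Procesi, \emph{Young diagrams and determinantal varieties}, Invent. Math. 56 (1980), 129--165.

\bibitem[DES]{DES} H. Derksen, R. H. Eggermont, and A. Snowden, \emph{Topological noetherianity for cubic polynomials}, Algebra Number Theory 11 (2017).

\bibitem[D]{D} J. Draisma, \emph{Topological Noetherianity of polynomial functors}, J. Amer. Math. Soc. 32 (2019), \arXiv{1705.01419}.

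\bibitem[G1]{G1} K. Ganapathy, \emph{Non-noetherian GL-algebras in characteristic two}, \arXiv{2408.04630}.

\bibitem[G2]{G2} K. Ganapathy, \emph{Ideal-theoretic non-noetherianity of polynomial functors in positive characteristic}, \arXiv{2506.15134}.

\bibitem[LR]{LR} L. Li and E. Ramos, \emph{Local cohomology and the multi-graded regularity of $\FI^m$-modules}, \arXiv{1711.07964}.

\bibitem[N]{N} R. Nagpal, \emph{FI-modules and the cohomology of modular representations of symmetric groups}, \arXiv{1505.04294}.

\bibitem[NSS1]{NSS1} R. Nagpal, S. V Sam, and A. Snowden, \emph{Noetherianity of some degree two twisted commutative algebras}, \arXiv{1501.06925}.

\bibitem[NSS2]{NSS2} R. Nagpal, S. V Sam, and A. Snowden, \emph{Noetherianity of some degree two twisted skew-commutative algebras}, \arXiv{1610.01078}.

\bibitem[RW]{RW} C. Raicu and J. Weyman, \emph{The syzygies of some thickenings of determinantal varieties}, \arXiv{1411.0151}.

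\bibitem[SS1]{SS1} S. V Sam and A. Snowden, \emph{Introduction to twisted commutative algebras}, \arXiv{1209.5122}.

\bibitem[SS2]{SS2} S. V Sam and A. Snowden, \emph{GL-equivariant modules over polynomial rings in infinitely many variables. II}, \arXiv{1703.04516}.

\bibitem[SS3]{SS3} S. V Sam and A. Snowden, \emph{Sp-equivariant modules over polynomial rings in infinitely many variables}, \arXiv{2002.03243}.

\bibitem[S1]{S1} A. Snowden, \emph{Syzygies of Segre embeddings and $\Delta$-modules}, \arXiv{1006.5248}.

\bibitem[S2]{S2} A. Snowden, \emph{The spectrum of a twisted commutative algebra}, \arXiv{2002.01152}.

\bibitem[S3]{S3} A. Snowden, \emph{Stable representation theory: beyond the classical groups}, \arXiv{2109.11702}.

\end{thebibliography}

\end{document}
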